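\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\x}{\mathsf x}
\newcommand{\y}{\mathsf y}
\newcommand{\sC}{\mathsf C}
\newcommand{\db}{\,\bar d}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Qin}{Q_{\rm in}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title{Asymptotic stability of the superfluid state\\ for the Bogoliubov--de Gennes equations}
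\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the homogeneous BCS state of an infinite Fermi gas in $\R^3$ is asymptotically stable under the nonlinear Bogoliubov--de Gennes flow with contact interaction. Small trace class perturbations scatter to free quasi-particles, and the order parameter relaxes to its equilibrium value. This holds for every negative scattering length and every temperature $0<T<T_c$, with no spectral hypothesis and no symmetry assumption on the data. The uniform Penrose condition fails, because of the {\em Goldstone mode} at frequency zero and the {\em Higgs resonance} at the pair-breaking threshold. We show that these are the only degeneracies of the dispersion relation, and we bound its inverse near them. The nonlinear argument combines this bound with a normal form for the phase and with Schatten estimates for a dispersion law that is minimal on a sphere.
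\end{abstract}

\tableofcontents

\section{Introduction}

Consider the Bogoliubov--de Gennes (BdG) equations
\begin{equation}\label{BdG}
i\partial_t\Gamma=[H_\Delta,\Gamma],\qquad
\Gamma=\begin{pmatrix}\gamma&\alpha\\ \alpha^*&1-\bar\gamma\end{pmatrix},\qquad
H_\Delta=\begin{pmatrix}-\nabla^2-\mu&\Delta(t,x)\\ \overline{\Delta(t,x)}&\nabla^2+\mu\end{pmatrix}
\end{equation}
on $L^2(\R^3;\C^2)$. In BCS theory they govern an infinite gas of spin $\frac12$ fermions with chemical potential $\mu>0$, density matrix $\gamma$ and pair wave function $\alpha$. For a contact attraction, the order parameter is formally $\Delta=-g\,\alpha(t,x,x)$. Since $\alpha$ is singular on the diagonal, the coupling has to be renormalized in terms of the scattering length $a$, which we take negative. Fix a real radial $\eta\in C_c^\infty(\R^3)$ equal to one near the origin, and put $p=-i\nabla$, $\eta_\Lambda=\eta(p/\Lambda)$ and $\bar dp=(2\pi)^{-3}dp$. The self-consistency condition is
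\begin{equation}\label{self}
\lim_{\Lambda\to\infty}\Big[(\eta_\Lambda\alpha\eta_\Lambda)(t,x,x)+\frac{\Delta(t,x)}{g_\Lambda}\Big]=0,
\qquad \frac1{g_\Lambda}=-\frac1{8\pi a}+\int\frac{\eta_\Lambda(p)^2}{2|p|^2}\db p .
\end{equation}

The homogeneous equilibrium at temperature $T$ is $\Gamma_0=(1+e^{H_0/T})^{-1}$, where $H_0=H_{\Delta_0}$ and $\Delta_0$ is constant. For $\Delta_0>0$, condition \eqref{self} is the gap equation
\begin{equation}\label{gap}
-\frac1{4\pi a}=\int\Big(\frac{\theta}{E}-\frac1{|p|^2}\Big)\db p,\qquad
\xi=|p|^2-\mu,\quad E=\sqrt{\xi^2+\Delta_0^2},\quad \theta=\tanh\frac E{2T}.
\end{equation}
It has a solution exactly when $T$ is below a critical temperature $T_c>0$. This is the standard model of a superfluid Fermi gas \cite{Leggett,ERS}, and Br\"aunlich, Hainzl and Seiringer \cite{BrHS} derived \eqref{gap} from potentials of shrinking range. We ask whether the superfluid returns to $\Gamma_0$ after a local disturbance.

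The equilibrium theory is well developed; see the review \cite{HSe}. For ordinary pair potentials and finitely many particles, the Cauchy problem was solved in \cite{BSS}, the equations were derived from many-body dynamics in \cite{MPS}, and their Gross--Pitaevskii limit was justified in \cite{HSc}. The closest result on large times is due to Frank, Hainzl, Schlein and Seiringer \cite{FHSS}. They proved that, for translation-invariant states near $T_c$, the modulus of the order parameter stays almost constant.

For infinite gases without pairing, asymptotic stability was first proved by Lewin and Sabin \cite{LS} for the Hartree equation. Their result was extended in \cite{CHP,CdS,Hadama,BoHS}, and \cite{NY2} treats the Hartree--Fock equation. To our knowledge, asymptotic stability has not been proved for any state with $\Delta_0\neq0$. The methods of those papers do not apply to such states, for the reasons given below.

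From now on $a<0$, $\mu>0$ and $0<T<T_c$ are fixed. Rescaling space and time, we assume $\Delta_0=1$. In terms of the Pauli matrices,
\[
H_0=\xi\sigma_3+\sigma_1,\qquad \Delta=1+u_1-iu_2,\qquad H_\Delta=H_0+V,\qquad V=u\cdot\sigma:=u_1\sigma_1+u_2\sigma_2 .
\]

\subsection{Dispersion relation}

To first order, $u_1$ is the fluctuation of the amplitude of $\Delta$ and $-u_2$ is that of its phase. After a Fourier--Laplace transform, the linearized problem becomes
\[
M(z,k)\,\widetilde u(z,k)=\text{source},\qquad \Im z>0,\quad k\in\R^3 .
\]
The $2\times2$ matrix $M$ is given in \eqref{defM}. It is known in physics as the pair fluctuation matrix \cite{ERS,KTK}. The Hartree results above rest on a Penrose condition, which here would say that $M^{-1}$ is uniformly bounded.

\subsection{Goldstone and Higgs modes}

This condition fails at two places. Write $\zeta=(\tau,k)$ for a real frequency and $\kappa=|k|$. Gauge invariance makes $M$ degenerate at $\zeta=0$, which is the origin of the Goldstone sound mode \cite{Anderson}. A second degeneracy occurs at $\zeta=(\pm2,0)$, where the frequency is the energy needed to break a pair. It causes the slowly damped amplitude, or Higgs, oscillations \cite{VK,AP}. The damping of these modes at positive temperature is computed in the physics literature \cite{KTK,KuTK}.

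We measure the distances to these points, and the growth of $M$ at infinity, by
\[
\varrho=\min\{1,|\tau|+\kappa\},\qquad
\epsilon=\min\big\{1,\kappa+\big||\tau|-2\big|^{1/2}\big\},\qquad
\Omega=\jp{\tau-\tfrac12\kappa^2\sigma_2}^{1/4},
\]
and we set
\[
N(\zeta)=\Omega\,\operatorname{diag}(\epsilon^{1/2},\ \varrho\,\epsilon^{-1/2}).
\]

Pairing also weakens dispersion. The energy $E$ is minimal on the whole Fermi sphere $\xi=0$, and quasi-particles near that sphere decay only like $t^{-1/2}$.

\subsection{Main results}

Our first result replaces the Penrose condition.

\begin{theorem}\label{thm-linear}
For each $k\ne0$, the matrix $M(z,k)$ is analytic and invertible in $\Im z>0$, and its inverse is bounded there. There is a constant $C$ such that, for all $k\neq0$ and almost all $\tau$, the boundary values satisfy
\begin{equation}\label{penrose}
\|N(\zeta)\,M(\tau+i0,k)^{-1}N(\zeta)^*\|\le C .
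\end{equation}
\end{theorem}

For the nonlinear problem we use a space $X$ of solutions and a space $X'$ of test functions:
\begin{equation}\label{defX}
\begin{aligned}
\|u\|_X&=\|\epsilon^{-1/2}N\widetilde u\|_{L^2}=\|\Omega(\widetilde u_1,\varrho\epsilon^{-1}\widetilde u_2)\|_{L^2},\\
\|w\|_{X'}&=\|\epsilon^{1/2}N\widetilde w\|_{L^2}=\|\Omega(\epsilon\widetilde w_1,\varrho\widetilde w_2)\|_{L^2}.
\end{aligned}
\end{equation}
By \eqref{penrose}, $M^{-1}$ maps the dual of $X'$ into $X$. Lemma \ref{lem-embed} shows that $X\subset L^{5/2}_{t,x}+L^\infty_{t,x}$. The usual Strichartz argument \cite{Yajima} then gives a unitary propagator $U(t,s)$ for $H_\Delta$, which depends continuously on real $u\in X$.

A {\em solution} with initial state $\Gamma_0+\Qin$ is a real $u\in X$, vanishing for $t<0$, such that
\[
\Gamma(t)=U(t,0)(\Gamma_0+\Qin)U(0,t)
\]
satisfies \eqref{self} against all test functions in $C_c^\infty([0,\infty)\times\R^3)$. The bounds $0\le\Gamma\le1$ and the block structure in \eqref{BdG} are preserved if they hold initially. We shall not need them.

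\begin{theorem}\label{thm-main}
Let $a<0$, $\mu>0$ and $0<T<T_c$. There is $\delta_0>0$ such that, for every self-adjoint $\Qin$ with $\|\Qin\|_{\fS^1}\le\delta_0^2$, there is a unique global solution with $\|u\|_X\le\delta_0$. It satisfies
\[
\|u\|_X+\|\Delta-\Delta_0\|_{L^2_{t,x}+L^4_{t,x}}+\big\||\Delta|-\Delta_0\big\|_{L^2_{t,x}}
+\sup_{t\ge0}\|\Gamma(t)-\Gamma_0\|_{\fS^3}\lesssim\|\Qin\|_{\fS^1}.
\]
Moreover, there is $Q_\infty\in\fS^2$ such that
\[
\lim_{t\to\infty}\big\|\Gamma(t)-\Gamma_0-e^{-itH_0}Q_\infty e^{itH_0}\big\|_{\fS^3}=0 .
\]
\end{theorem}

The coupling need not be weak, and $\Qin$ need not have any derivatives or moments. The constant $\delta_0$ depends on $a,\mu,T$. We do not treat $T=0$, where there are no thermal quasi-particles to damp the sound mode.

The weights in \eqref{defX} put the whole Higgs singularity on the test function, where it is removed by a normal form at all scales. The Goldstone singularity is removed from the solution by a conjugation. What remains is a perturbation with square integrable coefficients, which we control in Schatten spaces.

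Several ingredients come from earlier work. Real zeros of $\det M$ are excluded by positivity of the static response and by the sign of the Plemelj term. This is a matrix version of the argument for the Lindhard function in \cite{LS} and \cite[Section 2.3]{NY1}. We use the Schatten restriction theorem of Frank and Sabin \cite{FS}, Strichartz norms of kernels as in \cite{CHP}, the factorization of potentials as in \cite{Hadama,BoHS}, and the variation spaces of \cite{HHK}. A quarter of a time derivative on the diagonal appears for bosons in \cite{GM}. Normal forms for a Goldstone singularity appear for the Gross--Pitaevskii equation in \cite{GNT}.

\subsection{Notation}

We write $\widehat g(t,k)=\int e^{-ik\cdot x}g\,dx$, $\widetilde g(z,k)=\int e^{izt}\widehat g\,dt$ and $\jp s=(1+|s|^2)^{1/2}$. Constants may depend on $a,\mu,T,\eta$. The Schatten spaces are $\fS^r$, and $\fS^\infty$ stands for all bounded operators. We freely use H\"older's inequality and complex interpolation in these spaces, and the bound $\|g(x)m(p)\|_{\fS^r}\lesssim\|g\|_r\|m\|_r$ for $r\ge2$; see \cite{Simon}.

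For time-dependent operators we put
\[
\cL=i\partial_t-[H_0,\cdot\,],\qquad (A|Q)=\int_\R\Tr(AQ)\,dt,\qquad A_\Lambda=\eta_\Lambda A\eta_\Lambda .
\]
The operator $\cL$ is a derivation and is antisymmetric for this pairing. We denote by $\cL^{-1}F$ and $\cL_*^{-1}F$ the solutions of $\cL Q=F$ that tend to zero at $t=-\infty$ and at $t=+\infty$, respectively.

\section{Fourier--Laplace analysis}

\subsection{Resolvent equation}

Write $p=P+k/2$, $q=P-k/2$ and $P_1=P\cdot k/\kappa$. Define $\x,\y$ by $\xi_p=\sinh(\x+\y)$ and $\xi_q=\sinh(\x-\y)$. Then
\begin{gather*}
S:=E_p+E_q=2\cosh\x\cosh\y,\qquad D:=E_p-E_q=2\sinh\x\sinh\y,\\
\ell:=\xi_p-\xi_q=2\kappa P_1=2\cosh\x\sinh\y .
\end{gather*}
After integration over the angle about $k$,
\begin{equation}\label{jac}
dP=\frac\pi\kappa E_pE_q\,d\x\,d\y\quad\text{on}\quad
\cosh^2\x\,\sinh^2\y\le\kappa^2\Big(\mu-\frac{\kappa^2}4+\sinh\x\cosh\y\Big).
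\end{equation}

If $\xi=\sinh s$, the eigenvectors of $H_0(p)$ with eigenvalues $\pm E$ are $e_\pm=(2E)^{-1/2}(\pm e^{\pm s/2},e^{\mp s/2})$. Let $\Pi_\pm$ be the corresponding projections. For $\iota=(\iota_1,\iota_2)\in\{\pm\}^2$ put
\[
\lambda_\iota=\iota_1E_p-\iota_2E_q,\quad n_\iota=\tfrac12(\iota_1\theta_p-\iota_2\theta_q),\quad
c^\iota_j=\jp{e_{\iota_1}(p),\sigma_je_{\iota_2}(q)},\quad (\sC_\iota)_{ij}=\overline{c_i^\iota}c_j^\iota .
\]
Then $n_\iota/\lambda_\iota>0$, and
\[
c^{++}=-\overline{c^{--}}=\frac{(\cosh\y,-i\sinh\y)}{\sqrt{E_pE_q}},\qquad
c^{+-}=\overline{c^{-+}}=\frac{(\sinh\x,-i\cosh\x)}{\sqrt{E_pE_q}} .
\]
We also write $\theta_\pm=\frac12(\theta_p\pm\theta_q)$ and $\mathsf d=\min\{\jp p,\jp q\}$. The dispersion matrix is
\begin{equation}\label{defM}
M(z,k)=-\frac1{4\pi a}+\int\Big[\frac1{|P|^2}-\sum_\iota\frac{n_\iota\,\sC_\iota}{\lambda_\iota-z}\Big]\db P .
\end{equation}
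The integrand is $O(|P|^{-4})$ at infinity, because $\theta_+\sC_{\pm\mp}=1\pm\sigma_2+O(\mathsf d^{-2})$.

\begin{lemma}\label{lem-lin}
Let $u\in X$ vanish for $t<0$. Let $w\in C_c^\infty(\R^4;\C^2)$ and $W=w\cdot\sigma$. Then
\[
\lim_{\Lambda\to\infty}\Big[(W_\Lambda|\cL^{-1}[V,\Gamma_0])+\frac2{g_\Lambda}\int w\cdot u\Big]=\int w\cdot\mathcal Mu,
\]
where $\mathcal Mu$ is the distribution with Fourier--Laplace transform $M\widetilde u$.
\end{lemma}

\begin{proof}
The transformed kernel of $\cL^{-1}[V,\Gamma_0]$ has component $n_\iota(z-\lambda_\iota)^{-1}c^\iota\cdot\widetilde u$ along $e_{\iota_1}(p)e_{\iota_2}(q)^*$. Apply Plancherel's formula on $\Im z=1$. The resulting multiplier is \eqref{defM}, with a factor $\eta_\Lambda(P)^2$ in the first term of the bracket and $\eta_\Lambda(p)\eta_\Lambda(q)$ in the second. These factors differ by $O(\kappa^2\Lambda^{-2})$ and vanish unless $|P|\lesssim\Lambda$. So the multiplier converges to $M$, with a polynomial bound that is uniform in $\Lambda$.
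\end{proof}

The second difference of $\theta/E$ has integral zero, and
\[
\frac12\Big(\frac{\theta_p}{E_p}+\frac{\theta_q}{E_q}\Big)=\frac{\theta_+S-\theta_-D}{2E_pE_q}.
\]
Hence \eqref{gap} splits $M=M^p+M^s$ into a pair-breaking part and a scattering part:
\[
M^p=\int\theta_+\Big[\frac S{2E_pE_q}-\frac{\sC_{+-}}{S-z}-\frac{\sC_{-+}}{S+z}\Big]\db P,\qquad
M^s=-\int\theta_-\Big[\frac D{2E_pE_q}+\frac{\sC_{++}}{D-z}+\frac{\sC_{--}}{D+z}\Big]\db P .
\]
Since $S^2-4\cosh^2\x=D^2+4\sinh^2\y=\ell^2$, we obtain
\begin{equation}\label{Mp}
M^p_{11}=\int(\ell^2+4-z^2)J\db P,\qquad M^p_{22}=\int(\ell^2-z^2)J\db P,\qquad
J=\frac{\theta_+S}{2E_pE_q(S^2-z^2)},
\end{equation}
and
\begin{equation}\label{static}
M(0,k)=\int\begin{pmatrix}\ell^2+4&0\\0&\ell^2\end{pmatrix}\Big(\frac{\theta_+}S-\frac{\theta_-}D\Big)\frac{\bar dP}{2E_pE_q}.
\end{equation}

We need two bounds on Cauchy integrals. In the second, we take $k$ along the first axis and put $\Phi=D/\kappa=2P_1\tanh\x$. This function is real analytic in $(P,\kappa)$, also at $\kappa=0$.

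\begin{lemma}\label{lem-cauchy}
Let $z,\omega\notin\R$.

(a) Let $h$ be supported in a ball of radius $R$ on which $|\nabla\Psi|\gtrsim L$, $|\partial^\beta\nabla\Psi|\lesssim LR^{-|\beta|}$ and $|\partial^\beta h|\lesssim R^{-|\beta|}$, with $\Psi$ real. Then
\[
\Big|\int h\,(\Psi-z)^{-j}dP\Big|\lesssim R^3(LR)^{-j},\qquad j=1,2 .
\]

(b) For bounded $\kappa$, and $h$ in a bounded set of Schwartz functions,
\[
\Big|\int\frac{h\,dP}{\Phi-\omega}\Big|\lesssim\min\{|\omega|^{-1/2},|\omega|^{-1}\}.
\]
\end{lemma}

\begin{proof}
For (a), write $(\Psi-z)^{-j}$ as a Laplace integral and use $|\int e^{it\Psi}h\,dP|\lesssim R^3\jp{tLR}^{-3}$.

For (b), average $h$ over rotations about $k$ and use the variables $P_1$ and $r=|P|^2\ge P_1^2$. Then $dP=\pi\,dP_1dr$, and $h,\partial_rh$ decay rapidly. The function $G=\tanh\x=D/\ell$ is the mean of $s/\jp s$ over the interval with endpoints $r+\kappa^2/4-\mu\pm\kappa P_1$. Hence
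\begin{equation}\label{Gr}
|G|<1,\qquad \partial_rG\gtrsim\jp r^{-3},\qquad|\partial_r^2G|\lesssim1 .
\end{equation}
Let $I=\int h\,(2P_1G-\omega)^{-1}dr$. If $|\omega|\ge4|P_1|$, the denominator is at least $|\omega|/2$. Otherwise put $\omega'=\omega/(2P_1)$ and integrate by parts:
\[
2P_1I=-\frac h{\partial_rG}\log(G-\omega')\Big|_{r=P_1^2}-\int\partial_r\Big(\frac h{\partial_rG}\Big)\log(G-\omega')\,dr .
\]
The last integral is bounded by using $G$ as the variable. With $\Phi_0(P_1)=\Phi(P_1,0,0)$, both cases give
\[
|I|\lesssim\frac{\jp{P_1}^{-2}}{|P_1|+|\omega|}\Big(1+\log_+\frac1{|\Phi_0-\omega|}\Big).
\]
The function $\Phi_0$ is analytic, and $\Phi_0'\ge1$ for large $|P_1|$. By compactness there is $n$ with $\sum_{j=1}^n|\Phi_0^{(j)}|\gtrsim1$, uniformly in $\kappa$. The sublevel set estimate gives $|\{|\Phi_0-\omega|\le s\}|\lesssim s^{1/n}$ for $s\le1$. So the logarithm is bounded in $L^2(dP_1)$, and Cauchy--Schwarz finishes the proof.
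\end{proof}

Let $S_0=\xi_p+\xi_q$. The difference $S-S_0$ is even in $P$, and
\begin{equation}\label{symb}
|\partial_P^\beta(S-S_0)|+|\partial_P^\beta(\theta_+\sC_{\pm\mp}-1\mp\sigma_2)|\lesssim\mathsf d^{-2-|\beta|}.
\end{equation}
Consequently, if $K$ is large,
\begin{equation}\label{grad}
|\nabla_PS-4P|\le|P|\ \text{ when }\max\{\kappa,|P|\}\ge K,\qquad \partial_{P_1}D\ge\kappa\ \text{ when }\kappa\ge K .
\end{equation}
For fixed $k\neq0$, let $\nu_S[m](\lambda)$ and $\nu_D[m](\lambda)$ be the densities of the images of $m\,dP$ under $S$ and $D$.

\begin{lemma}\label{lem-dos}
For $R\ge1$ and any fixed large $K$,
\begin{gather}
\nu_S[1_{|P|\le R}]\lesssim\frac R{\epsilon(\lambda,k)},\qquad\nu_S\big[|c_1^{+-}|1_{|P|\le R}\big]\lesssim R,\label{dosS}\\
\nu_D[|\theta_-|]\lesssim\jp\lambda^{-1}\ \text{ if }\kappa\le2K,\qquad \nu_D[|c^{++}|^2]\lesssim1\ \text{ if }\kappa\ge K.\label{dosD}
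\end{gather}
\end{lemma}

\begin{proof}
Where $\max\{\kappa,|P|\}\ge K$, \eqref{dosS} follows from \eqref{grad} and polar coordinates in $P$. Elsewhere use \eqref{jac} and polar coordinates in $(\x,\y)$, with radius $s$. There $S-2\sim s^2$, $\partial_sS\sim s$ and $|\y|\lesssim\kappa$. The density is thus $O(\kappa^{-1}\min\{1,\kappa/s\})$, and $|c_1^{+-}|\lesssim s$.

For $\kappa\le2K$ we have $|\theta_-|\lesssim|D|e^{-c|P|^2}$, $|D|\le|\ell|$ and $\partial_rD=\ell\,\partial_rG$. By \eqref{Gr}, the first density in \eqref{dosD} is at most $C\int_{|\ell|\ge|\lambda|}e^{-c'P_1^2}dP_1$. For the second, use \eqref{grad} and $|c^{++}|\lesssim\mathsf d^{-2}\le\jp{P_\perp}^{-2}$, where $P_\perp$ is the component of $P$ orthogonal to $k$.
\end{proof}

\subsection{Spectral stability}

We first rule out growing modes. For matrices, $\Im M=(M-M^*)/2i$.

\begin{proposition}\label{prop-herglotz}
If $k\ne0$ and $\Im z>0$, then $\Im(-M(z,k)/z)$ is positive definite. For bounded $\kappa$, we have $M(0,k)\gtrsim\operatorname{diag}(1,\kappa^2)$.
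\end{proposition}

\begin{proof}
The function $\theta/E$ has negative derivative in $E$. Hence $\theta_+/S-\theta_-/D$ is positive and continuous in $(P,k)$, including where $D=0$. By \eqref{static}, $M(0,k)>0$ for $k\neq0$, and the stated lower bound holds. The first claim follows from
\begin{equation}\label{herglotz}
M(z,k)=M(0,k)-z\sum_\iota\int\frac{n_\iota}{\lambda_\iota}\,\frac{\sC_\iota}{\lambda_\iota-z}\db P .\qedhere
\end{equation}
\end{proof}

\subsection{High frequencies}

At high frequency, $M$ is close to the inverse scattering amplitude of two free particles.

\begin{proposition}\label{prop-high}
If $K$ is large, \eqref{penrose} holds for $|\zeta|\ge K$.
\end{proposition}

\begin{proof}
Here $N=\Omega$. Let
\[
M_\infty=-\frac1{4\pi a}+\int\Big[\frac1{|P|^2}-\sum_\pm\frac{1\pm\sigma_2}{S_0\mp z}\Big]\db P
=\frac1{4\pi}\Big(-\frac1a+\sqrt{\frac{\kappa^2}4-\mu-\frac{z\sigma_2}2}\Big).
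\]
The square root has nonnegative real part and $a<0$. So $\Omega M_\infty^{-1}\Omega$ is bounded on the real axis. It remains to show that $\Omega^{-1}(M-M_\infty)\Omega^{-1}\to0$ as $|\zeta|\to\infty$.

Suppose first that $\kappa$ is large. Take a partition of unity by balls of radius $R\sim\min\{|P|,\mathsf d\}$. There are $O(1)$ balls of each dyadic size. By \eqref{symb} and \eqref{grad}, Lemma \ref{lem-cauchy}(a) applies to the phases $S_0+s(S-S_0)$, $0\le s\le1$, with $L\sim|P|$. On one ball, replacing $\theta_+\sC_{\pm\mp}$ by $1\pm\sigma_2$ costs $O(\mathsf d^{-2}R^2/L)$. Replacing $S$ by $S_0$ costs $O(\min\{\mathsf d^{-2}R/L^2,R^2/L\})$, where the first bound comes from differentiating in $s$.

The balls near $P=\pm k/2$ have $R\sim\mathsf d$ and $L\sim\kappa$. Those near $0$ have $R\sim L$ and $\mathsf d\sim\kappa$. The others have $R\sim L\sim\mathsf d\gtrsim\kappa$. The total cost is therefore $O(\kappa^{-1}\log\kappa)$. The terms with $\iota_1=\iota_2$ are $O(\kappa^{-1})$, by the same lemma on unit balls, because $\theta_-$ decays rapidly in $\mathsf d$.

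Now let $\kappa$ stay bounded and $|\tau|\to\infty$. Then $\Omega^{-1}\to0$, so it suffices that $M-M_\infty=O(1)$. For the terms with $\iota_1=\iota_2$ this follows from Lemma \ref{lem-cauchy}(b), since $\theta_-/\kappa$ is a Schwartz function uniformly in $\kappa$. In the other terms, large $|P|$ is treated as above, and for bounded $P$ the denominators are large.
\end{proof}

We fix such a $K$ for the rest of the paper. Since $M(-\tau+i0,k)=\overline{M(\tau+i0,k)}$, it remains to consider $\tau>0$ and $|\zeta|\le K$. There $|Nv|^2\sim\epsilon|v_1|^2+\varrho^2\epsilon^{-1}|v_2|^2$. So \eqref{penrose} follows from
\begin{equation}\label{crit}
|Nv|^2\lesssim|\jp{v,Mv}|+|\jp{\sigma_3v,Mv}|,\qquad v\in\C^2 .
\end{equation}

\subsection{Landau damping}

Waves of bounded phase velocity resonate with thermal quasi-particles. We show that this damps every polarization $v$.

\begin{proposition}\label{prop-landau}
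For any fixed $c_0>0$, \eqref{penrose} holds for $0<c_0\tau\le\kappa$ and $|\zeta|\le K$.
\end{proposition}

\begin{proof}
In this region $N^*N\sim\operatorname{diag}(1,\kappa^2)$. Put $\omega=\tau/\kappa$. The function $h=\theta_-/D$ is positive and Schwartz, and $c'=(c_1^{++},c_2^{++}/\kappa)$ is smooth with polynomial bounds, uniformly for $0\le\kappa\le K$.

For small $\omega$ use \eqref{herglotz}. The terms with $\iota_1\ne\iota_2$ contribute $O(\tau^2)$ on the diagonal and $O(\tau)$ off it. After multiplication by $\operatorname{diag}(1,\kappa^{-1})$ on both sides they are $O(\omega)$. With the same normalization, the other terms are $O(\omega^{1/2})$ by Lemma \ref{lem-cauchy}(b). Proposition \ref{prop-herglotz} thus gives \eqref{crit} for $\omega\le\omega_0$, with $\omega_0$ small.

For $\omega_0\le\omega\le1/c_0$, all Plemelj terms of $M$ have the same sign. Keeping the one with $\iota=(+,+)$, and writing $v'=(v_1,\kappa v_2)$, we get
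\[
-\Im\jp{v,Mv}\ge\frac{\pi\omega}{(2\pi)^3}\int_{\Phi=\omega,\ \nabla\Phi\ne0}h\,|c'\cdot v'|^2\,\frac{d\Sigma}{|\nabla\Phi|}.
\]
The right side is lower semicontinuous in $(\kappa,\omega,v')$, up to $\kappa=0$. As $|P_\perp|\to\infty$, we have $\Phi-2P_1\to0$ in $C^1$, locally uniformly in $P_1$. So the level set contains an unbounded regular piece on which $P_1\to\omega/2$. On that piece $c_2'/c_1'=-2iP_1/S$ is nonzero and tends to zero. Hence $c'\cdot v'$ cannot vanish identically unless $v'=0$. By compactness the right side is $\gtrsim|v'|^2$, which gives \eqref{crit}.
\end{proof}

\subsection{Pair breaking}

The remaining region contains the Higgs resonance.

\begin{proposition}\label{prop-pair}
If $c_0$ is small, \eqref{penrose} holds for $\kappa\le c_0\tau$ and $|\zeta|\le K$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem-cauchy}(b) with $\omega=\tau/\kappa$. For the first diagonal entry use also
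\[
\frac\Phi{\Phi-\omega}+\frac\Phi{\Phi+\omega}=\frac{\Phi^2}\omega\Big(\frac1{\Phi-\omega}-\frac1{\Phi+\omega}\Big).
\]
This gives $|M^s_{11}|\lesssim\kappa^2/\tau^2$, $|M^s_{12}|+|M^s_{21}|\lesssim\kappa^2/\tau$ and $|M^s_{22}|\lesssim\kappa^2$. Since $\varrho\sim\tau$ and $\epsilon\ge\kappa/\tau$, we get $\|N^{*-1}M^sN^{-1}\|\lesssim c_0$. It thus suffices to prove \eqref{penrose} for $M^p$, with a constant independent of small $c_0$.

\subsubsection*{Case 1: $\tau<2$}
Here $M^p$ is Hermitian and $J>0$. The shell $|\xi(P)|\le c\epsilon$ has measure $\sim\epsilon$. On it $J\gtrsim\epsilon^{-2}$, and $|\ell|\gtrsim\kappa$ on a fixed fraction of it. By \eqref{Mp},
\[
\int J\gtrsim\epsilon^{-1},\qquad M^p_{11}\gtrsim(\kappa^2+4-\tau^2)/\epsilon\gtrsim\epsilon .
\]
Since $J=O(|P|^{-6})$ at infinity, $\int\ell^2J\lesssim\kappa^2\int J$. Hence $-M^p_{22}\gtrsim\tau^2/\epsilon$. Now \eqref{crit} follows from $\Re\jp{\sigma_3v,M^pv}=M^p_{11}|v_1|^2-M^p_{22}|v_2|^2$.

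\subsubsection*{Case 2: $\tau=2+r^2$ with $0<r\le r_0$, $r_0$ small}
Here $\epsilon=r+\kappa$. The region in \eqref{jac} contains a rectangle $|\x|\le c$, $|\y|\le c\kappa$. Restrict the Plemelj term to this rectangle and bound $\theta_+$ below by a constant. The cross term in $|v_1\sinh\x-iv_2\cosh\x|^2$ is odd in $\x$ and drops out. Polar coordinates then give
\begin{equation}\label{impair}
-\Im\jp{v,M^pv}\gtrsim\frac{r^2|v_1|^2+|v_2|^2}{r+\kappa}.
\end{equation}
This proves \eqref{crit} for $r\ge c_1\kappa$, for any fixed $c_1>0$.

Let $r<c_1\kappa$. For small $c_1$, the disc $\mathcal D=\{S\le2+2r^2\}$ lies in the rectangle. As a function of $(\x,\y)$, $S$ has a nondegenerate minimum. So it maps smooth densities in the plane to densities that are smooth on $[2,3]$. Since $\tau$ is the midpoint of $[2,2+2r^2]$ and $\ell$ vanishes at the minimum,
\[
\Big|\int_{\mathcal D}J\Big|\lesssim\frac1\kappa,\qquad\Big|\int_{\mathcal D}\ell^2J\Big|\lesssim\frac{r^2}\kappa .
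\]
Outside $\mathcal D$ we have $J>0$, and $J\,dP\sim\kappa^{-1}(\x^2+\y^2)^{-1}d\x\,d\y$ for bounded $P$. Therefore
\[
0\le\int_{\mathcal D^c}J\lesssim\frac1\kappa\log\frac\kappa r,\qquad \kappa\lesssim\int_{\mathcal D^c}\ell^2J\lesssim1 .
\]
For small $c_1$ this gives $\Re M^p_{11}\ge c\kappa-Cr^2\kappa^{-1}\log(\kappa/r)\gtrsim\kappa$, and $\Re M^p_{22}\le C/\kappa$. By \eqref{dosS}, the off-diagonal entries of $\Im M^p$ are bounded. Hence
\[
\Re\jp{\sigma_3v,M^pv}\ge c\kappa|v_1|^2-C\kappa^{-1}|v_2|^2 .
\]
Together with \eqref{impair}, this proves \eqref{crit}.

\subsubsection*{Case 3: $2+r_0^2\le\tau\le K$}
For small $\kappa$, the only critical point of $S$ in $\{S\ge2+r_0^2/2\}$ is $P=0$, and it is nondegenerate. By Lemma \ref{lem-cauchy}(a), a small dyadic annulus $|P|\sim R$ contributes $O(R)$, uniformly in $\kappa$. The proof of that lemma shows that each localized piece is continuous in $(\tau,\kappa)$. So $M^p$ is continuous up to $\kappa=0$, and it suffices to show that $M^p(\tau+i0,0)$ is invertible.

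Let $I_j=\int\theta\,\xi^jE^{-1}(4E^2-z^2)^{-1}\db p$ and $s=\sqrt{z^2-4}$. At $k=0$,
\[
M^p=\begin{pmatrix}-s^2I_0&2izI_1\\-2izI_1&-z^2I_0\end{pmatrix},\qquad
\det M^p=-z^2\prod_\pm\int\frac{\theta\db p}{E\,(2\xi\pm s)} .
\]
At $z=\tau+i0$, the factor with the minus sign has nonzero imaginary part. So does the other factor if $s<2\mu$, and it is positive if $s\ge2\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-linear}}

Propositions \ref{prop-high}--\ref{prop-pair} give \eqref{penrose}. By Proposition \ref{prop-herglotz}, $M$ is invertible in $\Im z>0$, and $zM^{-1}$ has positive imaginary part. The entries of $M^{-1}$ therefore belong to the Smirnov class. For fixed $k\ne0$ their boundary values are bounded, by \eqref{penrose}. Smirnov's maximum principle shows that they are bounded in $\Im z>0$. \qed

\section{Dispersive estimates}

\subsection{Strichartz estimates for quasi-particles}

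Let $\cE f=e^{-itH_0}f$, viewed as a function of $(t,x)$. Write $1=\chi_l(p)+\chi_h(p)$, where $\chi_l\in C_c^\infty$ is radial and equal to one on a large ball.

\begin{lemma}\label{lem-str}
As operators from $L^2_x$ to $L^2_{t,x}$, and for $0<s\le\frac12$,
\begin{align}
\|g\chi_h\cE\|_{\fS^{10}}&\lesssim\|g\|_5,\label{S1}\\
\|g\jp p^{-s}\cE\|_{\fS^8}&\lesssim\|g\|_4+\|g\|_{L^{8/(1+2s)}_tL^4_x},\label{S2}\\
\|g\jp p^{-7/8}\cE\|_{\fS^\beta}&\lesssim\|g\|_r,\qquad(\beta,r)=(8,4),\ (5,\tfrac{10}3),\ (4,3).\label{S3}
\end{align}
Any bounded matrix Fourier multiplier may be inserted in front of $\cE$.
\end{lemma}

\begin{proof}
Since $\cE=\sum e^{\mp itE}\Pi_\pm$, it suffices to treat the scalar flow $e^{-itE}$. This also gives the last statement.

{\em Fixed time.} If a bounded multiplier $m$ has a kernel bounded by $A$, interpolation between $\fS^2$ and $\fS^\infty$ gives
\begin{equation}\label{interp}
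\|g_1m(p)g_2\|_{\fS^n}\lesssim A^{2/n}\|g_1\|_n\|g_2\|_n .
\end{equation}
On the support of $\chi_h$, the Hessian of $E$ is close to twice the identity. By dyadic stationary phase, the kernel of $\chi_h^2\jp p^{-2s}e^{-itE}$ is $O(|t|^{s-3/2})$ for $0\le s\le\frac12$. For radial $\chi\in C_c^\infty$ we claim that
\begin{equation}\label{hat}
\|g_1\chi e^{-itE}g_2\|_{\fS^4}\lesssim|t|^{-1/2}\|g_1\|_4\|g_2\|_4 .
\end{equation}
If $|t|\le1$, this follows from \eqref{interp}. It also does if $\chi$ vanishes near the Fermi sphere: the Hessian of $E$ then has rank at least two, so the kernel is $O(|t|^{-1})$.

Let $\chi$ be supported near the Fermi sphere, and let $|t|\geq1$. Van der Corput's lemma in $|p|$ bounds the kernel by $C|t|^{-1/2}|x|^{-1}$. Split the kernel by a smooth radial cutoff at $|x|\sim|t|^{1/2}$. The outer part is covered by \eqref{interp}. The multiplier of the inner part is
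\[
m_t(p)=\int(\chi e^{-itE})(p-|t|^{-1/2}v)\,\phi(v)\,dv,
\]
with $\phi$ a radial Schwartz function. On the support of $\chi$ we have $|\nabla E|\sim||p|-\sqrt\mu|$. Integration by parts in $v$ gives $|m_t(p)|\lesssim\jp{|t|^{1/2}(|p|-\sqrt\mu)}^{-2}$. By \cite[Theorem 2]{FS} for the unit sphere in $\R^3$, and scaling,
\[
\|g_1\,\delta(|p|-r)\,g_2\|_{\fS^4}\lesssim r^{1/2}\|g_1\|_4\|g_2\|_4 .
\]
Integrating against $|m_t(r)|\,dr$ proves \eqref{hat}.

{\em Space-time.} Suppose $\|g_1m^2e^{-itE}g_2\|_{\fS^n}\lesssim|t|^{2/\rho-1}\|g_1\|_n\|g_2\|_n$, with $n$ an integer and $2<\rho<2n$. Put $\cT=g\,m\,e^{-itE}$ and $f(t)=\|g(t)\|_n$. Expanding the trace and using H\"older's inequality,
\[
\Tr(\cT\cT^*)^n\lesssim\int\prod_{j\in\mathbb Z/n}f(t_j)^2|t_j-t_{j+1}|^{2/\rho-1}dt
=c\,\big\|f|\partial_t|^{-1/\rho}\big\|_{\fS^{2n}}^{2n}\lesssim\|f\|_\rho^{2n}.
\]
The last step is Cwikel's bound $\|f|\partial_t|^{-1/\rho}\|_{\fS^{\rho,\infty}}\lesssim\|f\|_\rho$ \cite[Theorem 4.2]{Simon}. The choice $n=\rho=5$ gives \eqref{S1}. For \eqref{S2} take $n=4$, with $\rho=4$ for $\chi_l$ and $\rho=8/(1+2s)$ for $\chi_h$. Finally, \eqref{S3} follows by interpolating \eqref{S2} at $s=\frac12$ with the elementary bound $\|g\jp p^{-13/8}\cE\|_{\fS^2}\lesssim\|g\|_2$.
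\end{proof}

\subsection{A trilinear estimate}

For an operator with kernel $Q(t,x,x')$, put $Q^\sharp(t,x)=\|Q(t,x,\cdot)\|_{L^2}$. We use the following spaces, with their natural norms.

\begin{itemize}
\item $\cV^\rho_\beta$: the function $e^{itH_0}Q(t)e^{-itH_0}$ is right-continuous, bounded, and of finite $\rho$-variation in $\fS^\beta$.
\item $\cZ$: $Q\in C_0(\R;\fS^2)\cap L^2\fS^2$ and $Q^\sharp,(Q^*)^\sharp\in L^{10/3}_{t,x}$.
\item $\cA_4$: $\jp p^{7/8}A$ and $A\jp p^{7/8}$ belong to $\cV_4^{32/9}$.
\item $\cA_\infty$: $\sup_t\|A(t)\|<\infty$ and $A^\sharp,(A^*)^\sharp\in L^2_tL^\infty_x$.
\item $\cK$: absolutely convergent superpositions of operators $g(t,x)e^{ih\cdot p}$, with $h\in\R^3$ and matrix-valued $g\in L^2_{t,x}\cap L^{5/2}_{t,x}$.
\end{itemize}
States will lie in $\cY=\cV_2^2+\cZ$, and test operators in $\cA=\cY+\cA_4+\cA_\infty$.

\begin{proposition}\label{prop-tri}
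We have
\[
|(A|[F,Q])|\lesssim\|A\|_\cA\|F\|_\cK\|Q\|_\cY,\qquad \|\cL^{-1}[F,Q]\|_\cY\lesssim\|F\|_\cK\|Q\|_\cY .
\]
Here $(A|FQ)$ means the trace of the weak integral $\int e^{itH_0}AFQe^{-itH_0}dt$, which is trace class, and $(A|QF)=\overline{(A^*|F^*Q^*)}$. The pairing $(A_\Lambda|[F,Q])$ obeys the same bound and converges as $\Lambda\to\infty$.
\end{proposition}

\begin{proof}
Put $\cT_Q(g)=g\,Q(t)e^{-itH_0}:L^2_x\to L^2_{t,x}$. We first transfer Lemma \ref{lem-str} to the variation spaces. If $\|gm\cE\|_{\fS^{\beta_1}}\lesssim\|g\|_r$ is one of the bounds \eqref{S1}, \eqref{S3}, then
\begin{equation}\label{transfer}
\|\cT_{mQ}(g)\|_{\fS^\beta}\lesssim\|g\|_r\|Q\|_{\cV^\rho_{\beta_2}},\qquad\text{provided}\quad
\frac1\beta=\frac1{\beta_1}+\frac1{\beta_2},\quad\frac1{\min\{\beta,2\}}<\frac1r+\frac1\rho .
\end{equation}
To see this, let $\beta'=\min\{\beta,2\}$ and $1/\rho'=1/\beta'-1/r$, so that $\rho'>\rho$. A function of unit $\rho$-variation lies within $2^{-n}$ of a step function with $O(2^{n\rho})$ steps. It is therefore an absolutely convergent combination of step functions $\sum_j1_{I_j}Q_j$ with $\sum\|Q_j\|_{\fS^{\beta_2}}^{\rho'}\le1$; compare \cite{HHK}. For such a step function, the operators $\cT_j=1_{I_j}gm\cE Q_j$ have orthogonal ranges. Hence $\|\sum\cT_j\|_{\fS^\beta}^{\beta'}\le\sum\|\cT_j\|_{\fS^\beta}^{\beta'}$, and H\"older's inequality in $j$ gives \eqref{transfer}.

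For $Q\in\cV_2^2$ and $A\in\cA_4$ of norm one, we obtain
\begin{gather}
\|\cT_{\chi_lQ}(g)\|_{\fS^{8/5}}\lesssim\|g\|_4,\qquad\|\cT_{\chi_hQ}(g)\|_{\fS^{5/3}}\lesssim\|g\|_5,\label{TQ}\\
\|\cT_{A^*}(g)\|_{\fS^\beta}\lesssim\|g\|_r,\qquad(\beta,r)=(\tfrac83,4),\ (\tfrac{20}9,\tfrac{10}3),\ (2,3).\label{TA}
\end{gather}
Since $\|\cT_Q(g)\|_{\fS^2}=\|gQ^\sharp\|_2$, \eqref{TQ} also shows that $(\chi_lQ)^\sharp\in L^4$ and $(\chi_hQ)^\sharp\in L^{10/3}$.

All the spaces are invariant under adjoints and translations. So it suffices to bound $(A|gQ)$. For any factorization $g=g_1g_2$, the weak integral equals $\cT_{A^*}(g_1^*)^*\cT_Q(g_2)$.

If $A\in\cY$, use two Hilbert--Schmidt factors. Each piece of $A^*$ and $Q$ lies in $L^4$ or $L^{10/3}$, so we need $g\in L^2\cap L^{20/9}\cap L^{5/2}$, which holds. If $A\in\cA_\infty$, then $Ag\in L^1\fS^2$, while $Q\in L^\infty\fS^2$.

If $A\in\cA_4$, split $Q=\chi_lQ_1+\chi_hQ_1+Q_2$, with $Q_1\in\cV_2^2$ and $Q_2\in\cZ$. Factor $g\in L^2$ as $L^4\cdot L^4$, $L^{10/3}\cdot L^5$ and $L^3\cdot L^6$, respectively. Use \eqref{TA}, \eqref{TQ} and $Q_2^\sharp\in L^3$. The reciprocal Schatten exponents add up to $1$, $\frac{21}{20}$ and $1$. This proves the first bound.

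The second bound follows by duality, taking for $A$ the step functions with $\sum\|A_j\|_{\fS^2}^2\le1$. Finally, $\eta_\Lambda$ is convolution with an approximate identity, so $\|A_\Lambda\|_\cA\lesssim\|A\|_\cA$. Convergence follows by dominated convergence, applied to the steps in the variation spaces and to the kernels in $\cZ$ and $\cA_\infty$.
\end{proof}

\subsection{Linear response}

Fix smooth even cutoffs $\chi_G$ and $\chi_H$, equal to one near $\zeta=0$ and near $\zeta=(\pm2,0)$ respectively, and supported within distance $\frac1{10}$ of these points. Let $X_0$ be the space with norm $\|\Omega(\widetilde v_1,\epsilon^{-1}\widetilde v_2)\|_2$. We decompose
\[
u=u^r+(0,\varphi),\quad\widetilde\varphi=\chi_G\widetilde u_2;\qquad
w=w^r+w^H+(0,w^G),\quad\widetilde w^H=\chi_H\widetilde w,\quad\widetilde w^G=\chi_G\widetilde w_2,
\]
and write $V^r=u^r\cdot\sigma$, $W^r=w^r\cdot\sigma$ and $W^H=w^H\cdot\sigma$. By definition,
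\[
\|u^r\|_{X_0}+\|\nabla_{t,x}\varphi\|_2\lesssim\|u\|_X,\qquad
\|w^r\|_{X_0}+\|\epsilon\widetilde w_1^H\|_2+\|w_2^H\|_2+\|\nabla_{t,x}w^G\|_2\lesssim\|w\|_{X'} .
\]

\begin{lemma}\label{lem-embed}
With the corresponding norm bounds, we have
\[
X_0\subset L^2\cap L^{5/2},\qquad\varphi,w^G\in L^4\cap L^2_tL^6_x\cap C_0(\R;L^3),\qquad
\widetilde w^H\in L^{18/13},\qquad w^H\in L^{18/5}\cap L^2_tL^6_x .
\]
For $\varphi$, $w^G$ and $w^H$, all Lebesgue exponents may be increased.
\end{lemma}

\begin{proof}
For $v\in X_0$, let $\psi=v_1-iv_2$, and let $\psi_L$ be its dyadic part with $\jp{\tau-\kappa^2/2}\sim L^2$. Then $\sum_LL\|\psi_L\|_2^2\lesssim\|v\|_{X_0}^2$. The ordinary Strichartz estimate gives $\|\psi_L\|_{10/3}\lesssim L\|\psi_L\|_2$. By real interpolation, $\psi\in L^{5/2,2}\subset L^{5/2}$. The function $v_1+iv_2$ is treated in the same way. The other claims follow from the Sobolev, trace, Hausdorff--Young and Bernstein inequalities, and from $\epsilon^{-1}\in L^{9/2}_{\rm loc}$.
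\end{proof}

For a matrix symbol $m(p,q)$, let $\Op(g,m)$ be the operator with Fourier kernel $(2\pi)^{-3}\widehat g(t,p-q)m(p,q)$. The blocks of an operator $F$ are $F_\iota=\Pi_{\iota_1}F\Pi_{\iota_2}$. On the block $\iota$, $\cL$ acts as multiplication by $\tau-\lambda_\iota$, and $[\,\cdot\,,\Gamma_0]$ as multiplication by $n_\iota$.

\begin{proposition}\label{prop-response}
The following hold for both $\cL^{-1}$ and $\cL_*^{-1}$.

(a) Let $v\in X_0$ and $F=v\cdot\sigma$. Then $\cL^{-1}[F,\Gamma_0]$ and $\cL^{-1}F_{\pm\mp}$ are bounded in $\cY$ by $C\|v\|_{X_0}$. So is $\cL^{-1}F$ if $\widehat v$ is supported in $\kappa\ge K$.

(b) If $\widetilde g$ is supported in $|\zeta|\le1$ and $|m(p)|\lesssim\jp p^{-1}$, then $\|\cL^{-1}[g\,m(p),\Gamma_0]\|_\cY\lesssim\|g\|_2$.
\end{proposition}

\begin{proof}
We use two bounds for a single block $F=\Op(g,m)$. Let $\nu$ stand for $\nu_S$ or $\nu_D$, according to the block. Plancherel's formula on each interval of a partition gives
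\begin{equation}\label{res}
\|\cL^{-1}F\|_{\cV_2^2}^2\lesssim\sup_{\lambda,k}\nu[|m|^2]\ \|g\|_2^2 .
\end{equation}
Next, a Hilbert-valued function $f$ with spectrum in $[-L,L]$ has supremum and $2$-variation $O(L^{1/2}\|f\|_2)$. Indeed, $\|f(t)-f(s)\|^2\lesssim\int_s^t(L\|f\|^2+L^{-1}\|f'\|^2)$. Summing dyadically,
\begin{equation}\label{nonres}
\|\cL^{-1}F\|_{\cV_2^2}\lesssim L^{-1/2}\|F\|_{L^2\fS^2}\quad\text{if }|\tau-\lambda_\iota|\ge L\text{ on the Fourier support of }F .
\end{equation}

The diagonal blocks in (a) and (b) are covered by \eqref{res} and \eqref{dosD}. Taking adjoints, it remains to treat the block $(+,-)$. With $\psi=v_1-iv_2$, we have $c^{+-}\cdot v=c_1^{+-}\psi+O(\jp P^{-2})v_2$. So two cases suffice.

\subsubsection*{Case 1: $|m|\lesssim\jp P^{-1}$ and $\epsilon^{-1}\widetilde g\in L^2$}
Let $g_\delta$ be the dyadic part of $g$ with $\epsilon(\zeta)\sim\delta$. By \eqref{dosS}, $\nu_S[|m|^2]\lesssim1/\epsilon(\lambda,k)$. On the set $\epsilon(S,k)\ge c\delta$, \eqref{res} gives the bound $\delta^{-1/2}\|g_\delta\|_2$. On the complement, $|\tau-S|\gtrsim\delta^2$ if $c$ is small, and $P$ lies in a set of measure $O(\delta)$. There \eqref{nonres} gives the same bound. Finally, $\sum_\delta\delta^{-1/2}\|g_\delta\|_2\lesssim\|\epsilon^{-1}\widetilde g\|_2$.

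\subsubsection*{Case 2: $|m|\lesssim|c_1^{+-}|$ and $g=\psi$}
Split $m=\sum m_R$ over disjoint dyadic shells $\jp P\sim R$. Squared $2$-variations are subadditive over these orthogonal pieces. With $\psi_L$ as in Lemma \ref{lem-embed}, the terms with $L\ge cR$ are bounded in $\cV_2^2$ by \eqref{res} and \eqref{dosS}, since
\[
\sum_RR\sum_{L\ge cR}\|\psi_L\|_2^2\lesssim\|v\|_{X_0}^2 .
\]
For $L<cR$ we have $|\tau-S|\gtrsim R^2$, because $S=2|P|^2+\kappa^2/2+O(1)$. So $Z_{L,R}=\cL^{-1}\Op(\psi_L,m_R)$ satisfies $\|Z_{L,R}\|_{L^2\fS^2}\lesssim R^{-1/2}\|\psi_L\|_2$. The sum $Z$ of these terms lies in $L^2\fS^2$.

After multiplication by $e^{it\kappa^2/2}$, the Fourier kernel of $Z_{L,R}$ has time spectrum of size $O(L^2)$. The kernel of $Z$, so modified, therefore has squared supremum and squared $2$-variation bounded by
\[
C\sum_R\Big(\sum_{L<R}LR^{-1/2}\|\psi_L\|_2\Big)^2\lesssim\sum_LL\|\psi_L\|_2^2 .
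\]
In particular the series converges uniformly, and $Z\in C_0(\R;\fS^2)$. If an operator has Fourier kernel $e^{-it\kappa^2/2}f(p,q)$, its kernel at $(x,x-h)$ solves a free Schr\"odinger equation in $(t,x)$ for each $h$. It is thus bounded in $L^{10/3}_{t,x}L^2_h$ by $C\|f\|_2$, and the same holds for the adjoint. The decomposition into step functions transfers this bound to $Z$. Hence $Z\in\cZ$.
\end{proof}

We also need to pair two perturbations directly.

\begin{lemma}\label{lem-two}
Let $F_j=\Op(g_j,m_j)$, where $\widehat g_1$ is supported in $\kappa\le2K$ and $|m_1(q,p)||m_2(p,q)|\lesssim\jp P^{-2}$ there. Then
\[
(F_1|\cL^{-1}[F_2,\Gamma_0])=\int\widetilde g_1(-\zeta)\,\widetilde g_2(\zeta)\,\Xi(\zeta)\,d\zeta,
\]
and on $\kappa\le2K$ the following hold:

(i) $\|\Xi\|_4+\|\epsilon\Xi\|_{36}\lesssim1$;

(ii) $\|\Xi\|_{36}\lesssim1$ if $m_1$ or $m_2$ is a scalar symbol times $\sigma_1$;

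(iii) $|\Xi|\lesssim1$ on $|\zeta|\le1$ if the $m_j$ are bounded together with all their derivatives.
\end{lemma}

\begin{proof}
Up to a constant,
\[
\Xi=\sum_\iota\int\frac{n_\iota\operatorname{tr}\big(m_1(q,p)\Pi_{\iota_1}(p)m_2(p,q)\Pi_{\iota_2}(q)\big)}{\tau+i0-\lambda_\iota}\,dP .
\]
For fixed $k$ this is the Cauchy transform of a density. By Lemma \ref{lem-dos}, that density is $O(\epsilon^{-1}\jp\lambda^{-1/2})$, and it is $O(\jp\lambda^{-1/2})$ in case (ii). The Hilbert transform is bounded on $L^4$ and $L^{36}$. It is also bounded on $L^{36}(\epsilon^{36}d\tau)$, uniformly in $k$, because $\epsilon^{36}\sim\min\{1,(\kappa^2+||\tau|-2|)^{18}\}$ is a Muckenhoupt $A_{36}$ weight \cite[Chapter V]{Stein}. This proves (i) and (ii).

In (iii), the denominators with $\iota_1\ne\iota_2$ are $\gtrsim\jp P^2$. The other terms have the form $\int h\,(\Phi\mp\omega)^{-1}\Phi\,dP=\int h\pm\omega\int h\,(\Phi\mp\omega)^{-1}$, with $h$ Schwartz. They are bounded by Lemma \ref{lem-cauchy}(b).
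\end{proof}

\subsection{The dual equation}

We shall often move multipliers past functions of bounded frequency. Suppose that $\widehat g$ is supported in a fixed ball, and that $m(p,q)$ and all its derivatives are $O(\jp q^{-s})$ for bounded $p-q$. Fourier expansion of the symbol in $k$ gives
\begin{equation}\label{commute}
\Op(g,m)=\int g(t,x-h)\,m_h(p)\,dh,\qquad|\partial^\beta m_h|\lesssim_{\beta,n}\jp h^{-n}\jp p^{-s}.
\end{equation}
There is a similar formula with the multipliers on the left.

We call an operator {\em soft} if it is an absolutely convergent superposition of terms $g(t,x)m(p)$, where $\widehat g$ is supported in $\kappa\le2K$ and $m$ and its derivatives are $O(\jp p^{-1})$. The size of such a term is $\|g\|_{L^2_{t,x}}+\|g\|_{L^4_tL^2_x}$ times a fixed, sufficiently high seminorm of $m$.

The matrix $\sigma_2$ anticommutes with $H_0$. So $b=\frac12\sigma_2H_0^{-1}$ satisfies $[H_0,b]=-\sigma_2$, and for any function $f(t,x)$,
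\begin{equation}\label{ward}
f\sigma_2=\cL(fb)+F[f],\qquad F[f]=-\big(\sigma_3(\nabla^2f+2i\nabla f\cdot p)+i\partial_tf\big)\,b .
\end{equation}
For $f=\varphi$, $w^G$ or $w_2^H$, the operator $F[f]$ is soft, of size $O(\|\nabla_{t,x}f\|_2)$.

\begin{proposition}\label{prop-dual}
If $W$ is soft of size one, then $\|\cL_*^{-1}W\|_\cA\lesssim1$. Moreover,
\[
\|\cL_*^{-1}W^r\|_\cA+\|\cL_*^{-1}W^H\|_\cA\lesssim\|w\|_{X'} .
\]
\end{proposition}

\begin{proof}
Let $W$ be soft. By \eqref{commute}, both $\jp p^{7/8}W$ and $W\jp p^{7/8}$ are superpositions of terms $\jp p^{-1/16}g\,m(p)\jp p^{-1/16}$ with $m$ bounded. Apply \eqref{S2} with $s=\frac1{16}$ to two factors of modulus $|g|^{1/2}$. The Duhamel integral of such a term over an interval $I$ then has $\fS^4$ norm at most $C\|g\|_{L^2_IL^2_x}+C\|g\|_{L^{32/9}_IL^2_x}$. Hence $\cL_*^{-1}W\in\cA_4$.

For $W^r$, Proposition \ref{prop-response} covers everything except the diagonal blocks with $\kappa\le2K$. These are soft, since their symbols are $O(\jp q^{-2})$ and $H^{1/4}(\R)\subset L^4(\R)$.

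For $w_2^H\sigma_2$ use \eqref{ward}. The operator $w_2^Hb$ belongs to $\cA_\infty$, by Lemma \ref{lem-embed} and \eqref{commute}.

It remains to treat $f\sigma_1$ with $f=w_1^H$. We normalize $\|\epsilon\widetilde f\|_2=1$. For a diagonal block, with symbol $m$, define $f'$ by $\widetilde f'=\widetilde f/\tau$. Then
\[
\Op(f,m)=\cL\Op(f',m)\pm\Op(f',Dm).
\]
As before, $\Op(f',m)\in\cA_\infty$. The last term is soft, because $D=2(k\cdot P)\tanh\x$ and $\nabla_xf\in L^2$.

For an off-diagonal block, let $\Sigma_\delta=\{\delta/2<\max(|\xi_p|,|\xi_q|)\le\delta\}$, for $\delta\in2^{\mathbb Z}$. On $\Sigma_\delta$ we split $f=f_\delta+(f-f_\delta)$, where $\widetilde f_\delta=1_{\epsilon\ge c\delta}\widetilde f$ and $c$ is small.

\subsubsection*{The resonant part}
We have $f_\delta=0$ unless $\delta\lesssim1$, so the momenta are bounded. Also $\sum\delta^2\|f_\delta\|_2^2\lesssim1$. By the addition formula for $\sinh\x$, the symbol is a sum of two products $m_1(p)m_2(q)$, each $O(\delta)$ on $\Sigma_\delta$. The set $\Sigma_\delta$ is a disjoint union of two product sets. In one of them $|\xi_p|\in(\delta/2,\delta]$, and in the other $|\xi_q|\in(\delta/2,\delta]$.

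This gives four families of operators indexed by $\delta$. Within each family, either the ranges or the ranges of the adjoints are orthogonal, so squared $\fS^4$ norms are subadditive. By \eqref{S3}, the Duhamel integral over $I$ has squared $\fS^4$ norm at most $C\sum_\delta\delta^2\|f_\delta\|^2_{L^2(I\times\R^3)}$. This part therefore lies in $\cA_4$.

\subsubsection*{The nonresonant part}
If $\epsilon<c\delta$, then on $\Sigma_\delta$ we have $|\tau\mp S|\gtrsim\min\{\delta,\delta^2\}$ and $|c_1^{+-}|\lesssim\min\{1,\delta\}$. Dividing by $\tau\mp S$ gives a solution $A$ with
\[
|\widetilde A(\tau,p,q)|\lesssim\frac{|\widetilde f(\zeta)|}{\epsilon+|\xi_p|+|\xi_q|}.
\]
Thus $\|A(t)\|\lesssim\int\epsilon^{-1}|\widetilde f|\,d\zeta\lesssim1$, because $\epsilon^{-2}\in L^2_{\rm loc}$. By approximation, $A(t)\to0$ as $t\to\infty$.

Put $j(r)=r^2\int_{\mathbb S^2}\|\widetilde f(\cdot,r\omega)\|_{L^2_\tau}d\omega$. Then $\|j\|_{L^2(dr)}\lesssim\|\kappa\widetilde f\|_2\le1$, and $j$ has bounded support. Plancherel's formula and Minkowski's inequality give
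\[
\|A^\sharp\|_{L^2_tL^\infty_x}\lesssim\Big\|\int\|\widetilde A(\cdot,q+k,q)\|_{L^2_\tau}dk\Big\|_{L^2_q}
\lesssim\Big\|\int_0^\infty\frac{j(r)\,dr}{r+|\xi_q|}\Big\|_{L^2_q}\lesssim1 .
\]
The last step uses Hilbert's inequality near the Fermi sphere, and the square integrability of $1/\xi_q$ away from it. The adjoint is treated in the same way. So $A\in\cA_\infty$.
\end{proof}

\section{Nonlinear stability}

\subsection{Removing the phase}

We first solve the linear equation for $\Gamma$ with a given $u$. In this subsection and the next, $u$ is any small element of $X$. It need not be real or vanish for $t<0$. The phase $\varphi$ need not be square integrable, and we remove it by conjugating with
\[
\cG=1+B,\qquad B=\varphi b .
\]
By Lemma \ref{lem-embed} and \eqref{commute}, for $|s|\le2$,
\begin{equation}\label{B}
\|\jp p^sB\jp p^{2-s}\|_{L^2\fS^\infty}+\|\jp p^sB\jp p^{1-s}\|_{L^4\fS^4\cap L^\infty\fS^4}+\|B\|_{C_0(\R;\fS^3)}\lesssim\|u\|_X .
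\end{equation}
The same bounds hold for $[B,\Gamma_0]$. In particular $\cG$ is invertible.

Define $V'=\cG^{-1}(V\cG-\cL\cG)$. By \eqref{ward}, $\cG V'=V^r+F[\varphi]+VB$. Equivalently,
\begin{equation}\label{Vprime}
V'=V_1+V_2+V_3,\qquad V_1=V^r+F[\varphi],\quad V_2=\varphi^2\sigma_2b,\quad V_3=V^rB-BV' .
\end{equation}

\begin{proposition}\label{prop-state}
Let $Q^0(t)=1_{t\ge0}\,e^{-itH_0}\cG(0)^{-1}\Qin\cG(0)e^{itH_0}$. The equation
\begin{equation}\label{Qeq}
Q=Q^0+\cL^{-1}[V',\Gamma_0]+\cL^{-1}[V',Q]
\end{equation}
has a unique solution in $\cY$. It is analytic in $u$, and $\|Q\|_\cY\lesssim\|\Qin\|_{\fS^1}+\|u\|_X$. If $u$ is real and vanishes for $t<0$, then
\[
\Gamma:=\cG(\Gamma_0+Q)\cG^{-1}
\]
equals $\Gamma_0$ for $t<0$, and $U(t,0)(\Gamma_0+\Qin)U(0,t)$ for $t\ge0$.
\end{proposition}

\begin{proof}
The multipliers $b$ and $p_jb$ are classical symbols of negative order, so their kernels are integrable. By Lemma \ref{lem-embed}, $\cG V'\in\cK$, and multiplication by $B$ has norm $O(\|\varphi\|_\infty)$ on $\cK$. A Neumann series gives $\|V'\|_\cK\lesssim\|u\|_X$. Since $b\in L^2(dp)$ and $\varphi\in L^2_tL^\infty_x$,
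\begin{equation}\label{V3}
\|V_3\|_{L^1\fS^2}\lesssim\|u\|_X^2 .
\end{equation}
Together with Proposition \ref{prop-response} for $V_1$ and $V_2$, this gives $\|\cL^{-1}[V',\Gamma_0]\|_\cY\lesssim\|u\|_X$. By Proposition \ref{prop-tri}, another Neumann series solves \eqref{Qeq}.

For Schwartz $u$, all these perturbations are bounded and integrable in time. The derivation property of $\cL$ gives
\begin{equation}\label{Geq}
\cL\Gamma=[V,\Gamma]+i\delta(t)\Qin .
\end{equation}
So, for real $u$, $\Gamma$ evolves by $U$ on each half-line and jumps by $\Qin$ at $t=0$. This extends to real $u\in X$ by density. Finally, $\Gamma(t)\to\Gamma_0$ in norm as $t\to-\infty$. If $u$ vanishes for $t<0$, this forces $\Gamma=\Gamma_0$ there.
\end{proof}

\subsection{Nonlinear estimates}

Let $\cR=\Gamma-\Gamma_0-\cL^{-1}[V,\Gamma_0]$ be what remains after subtracting the linear response.

\begin{proposition}\label{prop-nonlin}
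For Schwartz $w$ and $W=w\cdot\sigma$, we have, uniformly in $\Lambda\ge1$,
\[
|(W_\Lambda|\cR)|\lesssim\|w\|_{X'}\big(\|\Qin\|_{\fS^1}+\|u\|_X^2\big).
\]
The pairing converges as $\Lambda\to\infty$, and the limit is analytic in $u$.
\end{proposition}

\begin{proof}
For fixed $\Lambda$ we have $W_\Lambda\in L^1\fS^1$, so the pairing is analytic in $u$. By density and Cauchy's estimates, it suffices to prove the bound and the convergence for Schwartz $u$. Normalize $\|w\|_{X'}=1$ and put $\mathsf e=\|\Qin\|_{\fS^1}+\|u\|_X^2$. We drop the index $\Lambda$ from test operators. All bounds are uniform in $\Lambda$, since $\eta_\Lambda$ is scalar, commutes with $H_0$, and has uniformly bounded derivatives.

Put $Q_1=\cL^{-1}[V_1,\Gamma_0]$. By \eqref{ward}, $\cL^{-1}[V,\Gamma_0]=[B,\Gamma_0]+Q_1$. Hence $\cR=\cR_1+\cR_2+\cR_3$, where
\[
\cR_1=Q-Q_1,\qquad\cR_2=\cG Q\cG^{-1}-Q,\qquad\cR_3=-[B,\Gamma_0]B\cG^{-1}.
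\]
In the next three steps, $W$ denotes $W^r$, $W^H$, or a soft operator of size $O(1)$ with Schwartz coefficients. The part $w^G\sigma_2$ is treated afterwards.

\subsubsection*{Estimate of $\cR_1$}
We have $\cR_1=Q^0+\cL^{-1}[V',Q]+\cL^{-1}[V_2+V_3,\Gamma_0]$. Let $A=\cL_*^{-1}W$. Propositions \ref{prop-dual} and \ref{prop-tri} give
\[
|(W|Q^0)|\lesssim\|A(0)\|\,\|\Qin\|_{\fS^1}\lesssim\mathsf e,\qquad|(W|\cL^{-1}[V',Q])|=|(A|[V',Q])|\lesssim\mathsf e .
\]
The coefficient of $V_2$ has spectrum in $|\zeta|\le\frac15$. It does not interact with $W^H$. For the other $W$, Lemma \ref{lem-two}(iii) bounds its contribution by $C\|\varphi^2\|_2\lesssim\mathsf e$.

We turn to $V_3$. For the part of $W^r$ with $\kappa\ge K$, we have $A\in\cY\subset L^\infty\fS^2$, and we use \eqref{V3}. For $\kappa\le2K$ we use Lemma \ref{lem-two}. By \eqref{Vprime} and \eqref{commute}, $V_3$ is a superposition of operators $\Op(g,m)$ with $|m|\lesssim\mathsf d^{-2}$. Each $g$ is a translate of $\varphi$ times a function in $L^2$. These coefficients have total size $O(\mathsf e)$ in $L^{4/3}$, so their transforms have total size $O(\mathsf e)$ in $L^4$.

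It remains to check that $\Xi$ times the transformed coefficient of $W$ lies in $L^{4/3}$. If that coefficient is in $L^2$, this follows from (i). The only other one is $w_1^H$. For it we use (ii), $\widetilde w^H\in L^{18/13}$, and $\frac{13}{18}+\frac1{36}=\frac34$.

\subsubsection*{Estimate of $\cR_2$}
We have $(W|\cR_2)=(\cG^{-1}[W,B]\,|\,Q)$. If $W$ is $W^r$ or soft, then
\begin{equation}\label{WHS}
\|W\jp p^{-2}\|_{L^2\fS^2}+\|\jp p^{-2}W\|_{L^2\fS^2}\lesssim1 .
\end{equation}
By \eqref{B}, $\|[W,B]\|_{L^1\fS^2}\lesssim\|u\|_X$. This suffices, since $Q\in L^\infty\fS^2$.

For $W^H$, put $W'=[W^H,B]$. By \eqref{commute}, $W'$ is a superposition of terms $g\,m(p)$ with $m=O(\jp p^{-2})$. Here $g$ is a product of translates of $w^H$ and $\varphi$. It has bounded spectrum, and Lemma \ref{lem-embed} gives
\[
\|g\|_2+\|\widetilde g\|_{36/17}\lesssim\|w^H\|_{18/5}\|\varphi\|_4\lesssim\|u\|_X .
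\]
In particular $W'$ is soft, of size $O(\|u\|_X)$. Write
\[
(\cG^{-1}W'|Q)=-(\cG^{-1}BW'|Q)+(W'|\cR_1)+(W'|Q_1).
\]
In the first term, $\|BW'\|_{L^1\fS^2}\lesssim\|u\|_X^2$. The second term was estimated in the previous step. In the third, only the part $V^r$ of $V_1$ contributes, because of the time frequencies. We use Lemma \ref{lem-two}(ii) for $u_1^r\in L^2$, and (i) for $\epsilon^{-1}\widetilde u^r_2\in L^2$. Since $\frac{17}{36}+\frac12+\frac1{36}=1$, this term is $O(\mathsf e)$.

\subsubsection*{Estimate of $\cR_3$}
By \eqref{B},
\begin{equation}\label{R3}
\|\jp p^2\cR_3\|_{L^2\fS^2}\lesssim\|\jp p^2[B,\Gamma_0]\jp p^{-1}\|_{L^4\fS^4}\|\jp pB\|_{L^4\fS^4}\lesssim\mathsf e .
\end{equation}
With \eqref{WHS}, this settles $W^r$ and soft $W$. For $W^H$, write $\cR_3=-[B,\Gamma_0]B+[B,\Gamma_0]B^2\cG^{-1}$. The first term has time frequency at most $\frac15$ and does not contribute. For the second, each of the four factors $W^H\jp p^{-1}$, $\jp p[B,\Gamma_0]$, $B$ and $B$ lies in $L^4\fS^4$.

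\subsubsection*{The Goldstone part of the test function}
Let $B'=w^Gb$. It satisfies \eqref{B} with right side $O(1)$. By \eqref{ward}, $w^G\sigma_2=\cL B'+F[w^G]$. The second term is soft and has been treated. By \eqref{Geq}, $\cL\cR=[V,\Gamma-\Gamma_0]+i\delta(t)\Qin$. Therefore
\[
(\cL B'|\cR)=-i\Tr(B'(0)\Qin)-([B',V^r]\,|\,\Gamma-\Gamma_0)-([B',\varphi\sigma_2]\,|\,\Gamma-\Gamma_0).
\]
The first term is $O(\mathsf e)$.

In the second term, $\|[B',V^r]\|_{L^1\fS^2}\lesssim\|u\|_X$. The operator $\Gamma-\Gamma_0-[B,\Gamma_0]=\cG Q\cG^{-1}+\cR_3$ is bounded in $L^\infty\fS^2$ by $C(\|\Qin\|_{\fS^1}+\|u\|_X)$. What is left is $(V^r\,|\,[[B,\Gamma_0],B'])$. This is $O(\mathsf e)$, as in \eqref{WHS} and \eqref{R3}.

In the third term, $W''=[B',\varphi\sigma_2]$ is soft, of size $O(\|w^G\|_4\|\varphi\|_4)$. Its symbols are $O(\jp p^{-2})$, and its spectrum lies in $|\zeta|\le\frac15$. Write $\Gamma-\Gamma_0=\cR+Q_1+[B,\Gamma_0]$. The pairing with $\cR$ has been estimated, and the pairing with $Q_1$ is covered by Lemma \ref{lem-two}(iii). Finally,
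\[
(W''|[B,\Gamma_0])=\iint\widetilde w^G(-\zeta_1-\zeta_2)\,\widetilde\varphi(\zeta_1)\,\widetilde\varphi(\zeta_2)\,m(k_1,k_2)\,d\zeta_1d\zeta_2 .
\]
The function $m$ is smooth, being the integral in $p$ of a symbol of order $-4$. At $k_1=k_2=0$ that symbol is a multiple of $\operatorname{tr}([b,\sigma_2][b,\Gamma_0])$. This trace vanishes, because $[b,\sigma_2]=-H_0^{-1}$ and $[b,\Gamma_0]=-\frac\theta{2E}\sigma_2$. Hence $|m|\lesssim|k_1|+|k_2|$. Apply H\"older's inequality with exponents $4,2,4$ to the functions whose transforms are $|\widetilde w^G|$, $|k||\widetilde\varphi|$ and $|\widetilde\varphi|$. Since $\dot H^1(\R^4)\subset L^4$, the integral is $O(\mathsf e)$.

\subsubsection*{The limit $\Lambda\to\infty$}
Since $\cL_*^{-1}W_\Lambda=(\cL_*^{-1}W)_\Lambda$, the trilinear terms converge by Proposition \ref{prop-tri}. The operators $W'$ and $W''$ depend on $\Lambda$. They converge as soft operators, because their symbols have one more power of decay than is required. All other terms were bounded by H\"older's inequality or by Lemma \ref{lem-two}, and they converge by dominated convergence.
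\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

Let $\mathcal N(u)$ be the element of the dual of $X'$ defined by the limit in Proposition \ref{prop-nonlin}. Let $X_+$ be the space of real $u\in X$ that vanish for $t<0$. For small $u\in X_+$, Proposition \ref{prop-state} shows that $\mathcal N(u)$ is real and supported in $t\ge0$.

Condition \eqref{self} says that, for $w\in C_c^\infty(\R^4;\R^2)$,
\[
\int_0^\infty\Big[\Tr(W_\Lambda\Gamma)+\frac2{g_\Lambda}\int(w_1+w\cdot u)\,dx\Big]dt\longrightarrow0 .
\]
The contribution of the equilibrium tends to zero by \eqref{gap}. By Lemma \ref{lem-lin}, the condition is therefore $\mathcal Mu+\mathcal N(u)=0$.

By Theorem \ref{thm-linear}, the multiplier $M^{-1}$ defines a bounded operator $\mathcal M^{-1}$ from the dual of $X'$ to $X$. It preserves reality. It also preserves support in $t\ge0$, because $M(\cdot,k)^{-1}$ is bounded and analytic in $\Im z>0$ for each $k\ne0$. Thus a small $u\in X_+$ is a solution if and only if
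\[
u=-\mathcal M^{-1}\mathcal N(u).
\]
On the complex ball $\|u\|_X\le2\delta_0$, the right side is analytic and bounded by $C\delta_0^2$. By Cauchy's estimate, its Lipschitz constant on the ball of radius $\delta_0$ is $O(\delta_0)$. For small $\delta_0$ there is a unique fixed point in that ball of $X_+$. It satisfies $\|u\|_X\lesssim\|\Qin\|_{\fS^1}+\|u\|_X^2$, and hence $\|u\|_X\lesssim\|\Qin\|_{\fS^1}$.

The bounds on $\Delta$ follow from Lemma \ref{lem-embed}, since
\[
|\Delta-1|\le|u^r|+|\varphi|,\qquad\big||\Delta|-1\big|\le|u^r|+\tfrac12\varphi^2 .
\]
Finally,
\[
\Gamma-\Gamma_0=Q+[B,\Gamma_0+Q]\cG^{-1}.
\]
By \eqref{B}, the last term is $O(\|u\|_X)$ in $\fS^3$, and it tends to zero there as $t\to\infty$. The $\cZ$ component of $Q$ tends to zero in $\fS^2$. The $\cV_2^2$ component, conjugated by $e^{itH_0}$, has finite $2$-variation and so has a limit $Q_\infty\in\fS^2$. This proves the theorem. \qed

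\end{document}
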